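# The kinetic limit of Lorentz gases with untruncated power law and Coulomb interactions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider a classical particle in the force field of a Poisson distribution of fixed scatterers in $\mathbb R^3$, with potential $|x|^{-s}$ and no truncation. For repulsive scatterers and every $s>1$, we prove that the Boltzmann–Grad limit is given by the linear Boltzmann equation without cutoff. For $s=1$ and charges of any sign, we derive the linear Landau equation on the time scale shortened by the Coulomb logarithm. The convergence holds for the whole process, on any finite time interval, and in probability with respect to the scatterers. These limits were predicted by Nota, Simonella and Velázquez. We also show that for $1/2<s<1$ neither limit holds on the natural time scale.

**Keywords.** Lorentz gas, Holtsmark field, non-cutoff Boltzmann equation, Landau equation, Coulomb logarithm.

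## 1. Introduction.

In this paper we derive kinetic equations for a Newtonian particle moving among fixed random scatterers with potentials proportional to $|x|^{-s}$. Every scatterer acts on the particle at all times.

For scatterers of finite range the theory is classical. The linear Boltzmann equation was obtained in [G, S, BBS], and the linear Landau equation in [KP, DGL, DR].

Long range forces were studied by Nota, Simonella and Velázquez [NSV]. They constructed the total force, a generalized Holtsmark field, for $s>1/2$, and computed the size and the correlations of the deflections along straight lines. From this they predicted a Boltzmann equation for $s>1$, a Landau equation for $s=1$, and a dynamics with memory for $s<1$. Their passage to the kinetic equations (Claims 3.3 and 3.7 there) is formal, since it assumes that successive deflections are independent. The programme was continued in [NVW].

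The rigorous derivations known to us either truncate the potential or require a very fast decay. Truncated power laws are treated by Desvillettes and Pulvirenti [DP] for the planar Lorentz gas, and by Le Bihan [LB] for the fluctuations of an interacting gas, including the Coulomb logarithm. Potentials of infinite range decaying faster than exponentially are treated, for a moving background, by Ayi [A] and by Egginton and Theil [ET]. The recent derivation of a Landau equation in [BL] concerns compactly supported potentials.

Here we prove the predictions of [NSV] for exact power laws, in the whole range $s\ge1$ where a kinetic equation is expected. The difficulty is the instability of the motion. Removing a remote scatterer can change the trajectory completely, so a pathwise comparison with a truncated model is not available. Moreover, the scatterers ahead of the particle have already influenced its past.

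The proof has three steps.

1. A force of size $\varepsilon^n$, where $\varepsilon$ is the collision length and $n$ is large, has almost no effect on the *law* of the trajectory. It can be compensated by tiny displacements of the scatterers.
2. A scatterer ahead of the particle can therefore be moved, if its neighbours are moved so as to preserve finitely many multipole moments. This replaces independence.
3. We split the force according to the distance of the scatterers and identify the contribution of each scale. For the largest scales of the Coulomb field we use that $1/|x|$ is harmonic.

Stopping the particle before it approaches its own past, and concluding through a martingale problem, is the strategy of Kesten and Papanicolaou [KP]. Compensating a perturbation by a shift of the randomness is the basic idea of the Malliavin calculus, developed for jump processes by Bismut [B]. We combine it with the multiple shooting method of numerical analysis.

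Section 2 contains the results and the notation. Steps 1 and 2 are carried out in Section 3, and step 3 in Sections 4 and 5. Section 6 completes the proof of the main theorem, and Section 7 deals with $s<1$.

## 2. The model and the main result.

### 2.1 Definitions.

We use macroscopic units. Let $\mu$ be a probability measure on a finite set of nonzero charges, and put $m_2=\sum_q\mu(q)q^2$. Let $\omega=\{(y_i,q_i)\}$ be a Poisson process with intensity $\rho\,dy\,\mu(dq)$. Set
$$\Phi(x)=(\varepsilon/|x|)^s,\qquad K=-\nabla\Phi,\qquad F(x)=-\lim_{R\to\infty}\sum_iq_i\nabla\big[\Phi\,\chi(\cdot/R)\big](x-y_i).$$
Here $\chi$ is a smooth radial cutoff, equal to $1$ on $B(0,1)$ and supported in $B(0,2)$.

For $s>1/2$ the limit exists in probability, does not depend on the radial cutoff, and is a smooth gradient field away from the scatterers. It is the translation invariant field of [NSV, Theorem 2.6]. For $s\le1$ and non-neutral charges it is the field with compensating background.

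The tagged particle $Z_t=(X_t,V_t)$ solves $\dot X=V$, $\dot V=F(X)$. The initial datum is independent of $\omega$ and has a density $f_0$. We let $\varepsilon\to0$ with
$$\rho\varepsilon^2\to\lambda\quad(s>1),\qquad\qquad\rho\varepsilon^2|\log\varepsilon|\to\lambda\quad(s=1),\tag{2.1}$$
where $0<\lambda<\infty$.

Let $v'(v,b,q)$ be the outgoing velocity for the potential $q|x|^{-s}$, with incoming velocity $v$ and impact vector $b\perp v$. Let $\Pi_v$ be the projection on $v^\perp$, and $\Delta_{v_\perp}=\operatorname{div}_v\Pi_v\nabla_v$. Define
$$\mathcal L\phi(v)=\lambda|v|\sum_q\mu(q)\lim_{R\to\infty}\int_{b\perp v,\,|b|<R}\big[\phi(v'(v,b,q))-\phi(v)\big]db\qquad(s>1),$$
$$\mathcal L\phi(v)=\frac{2\pi\lambda m_2}{|v|}\,\Delta_{v_\perp}\phi(v)\qquad(s=1).$$
Let $Z^*=(X^*,V^*)$ be the Markov process with generator $v\cdot\nabla_x+\mathcal L$ and initial density $f_0$.

### 2.2 Statement.

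**Theorem 2.1.** *Let $s=1$, or let $s>1$ and all charges be positive. Assume (2.1). Let $f_0$ be any probability density and $T>0$.*

*(i) With probability tending to one the trajectory exists on $[0,T]$. The finite-dimensional distributions of $Z$ converge to those of $Z^*$, and $X\to X^*$ in law in $C([0,T])$. If $s=1$, then $Z\to Z^*$ in law in $C([0,T])$.*

*(ii) For every bounded continuous $\Psi$ and all times $t_1,\dots,t_k$,*
$$\mathbb E[\Psi(Z_{t_1},\dots,Z_{t_k})\mid\omega]\to\mathbb E\Psi(Z^*_{t_1},\dots,Z^*_{t_k})\quad\text{in probability.}$$
*In particular the density of $Z_t$ converges weakly to the solution of $(\partial_t+v\cdot\nabla_x)f=\mathcal Lf$, $f(0)=f_0$.*

For $s<1$ the time scale found in [NSV, Theorem 4.1] corresponds to $\rho\varepsilon^{2s}\to\lambda$. On that scale the conclusion fails.

**Proposition 2.2.** *Let $1/2<s<1$ and $\rho\varepsilon^{2s}\to\lambda\in(0,\infty)$. Along no sequence $\varepsilon\to0$ do the finite-dimensional distributions of $Z$ converge to those of a process $(X,V)$ with $X_t=X_0+\int_0^tV$, $V$ right continuous and $|V|$ constant.*

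**Remark 2.3.** In [NSV] the density is one and the potential is $(\epsilon/|x|)^s$. On a length scale $l$ this gives $\varepsilon=\epsilon/l$ and $\rho=l^3$. For $s>1$ and $l=\epsilon^{-2}$ we get $\lambda=1$. For $s=1$ and their scale $l=(4\pi\epsilon^2|\log\epsilon|)^{-1}$ we get $\lambda=3/(4\pi)$, so the diffusion coefficient at $|v|=1$ is $3m_2/2$. The value $m_2/2$ stated there comes from replacing $\log(l/\epsilon)$ by $|\log\epsilon|$.

### 2.3 Decomposition of the field.

By density in $L^1$ we may take $f_0$ Lipschitz, with compact support in $\{|x|\le R_0,\ v\ne0\}$. We fix a small $\eta>0$, then $\beta\le10^{-4}$ small in terms of $\eta,s,\mu$, and then $\gamma$ small in terms of $\beta$. Constants $c,C$ may depend on these choices and on test functions, but not on $\varepsilon$. Put
$$\mathcal K=\{|x|\le R_0+2(T+1)/\eta,\ \ \eta/2\le|v|\le2/\eta\},$$
and let $\mathbb B\subset\mathbb R^3$ be the ball about the origin of three times this spatial radius. We use the scales
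$$r_1=\varepsilon^{1-\beta},\qquad r_2=\varepsilon^{2/3-\beta},\qquad r_3=\begin{cases}\varepsilon^\beta&s>1,\\|\log\varepsilon|^{-1/2}&s=1,\end{cases}$$
$$\ell(r)=\max(r,\varepsilon^{2/3})^{1-\gamma},\qquad\tau=\ell(0),\qquad d_0=\varepsilon^{(2-\gamma)/3},\qquad d_1=\tau\varepsilon^{\beta/2}.$$

Choose a radial $\psi\in C_c^\infty(\{1/2<|x|<1\})$ with $\int_0^\infty\psi(t)t^{s-1}dt=1$. If $s\le2$ we also require that $\psi$ be orthogonal in $\mathbb R^3$ to the polynomials of degree at most $n_0=\lceil40/(\beta\gamma)\rceil$. This is possible because $t^{s-1},t^2,t^4,\dots$ are linearly independent. Then
$$\Phi=\int_0^\infty\Phi_r\,\frac{dr}r,\qquad\Phi_r(x)=(\varepsilon/r)^s\psi(x/r).$$
We write $\Phi_{<r}$ and $\Phi_{>r}$ for the integrals over $(0,r)$ and $(r,\infty)$, and use the same subscripts for $K$ and $F$. Note that $F=F_{>r}$ at distance more than $r$ from $\omega$. First and second moments give
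$$\mathbb E|F_r(x)|\le C\min(r/\varepsilon,\,r^{-1/2}),\qquad r\ge\varepsilon.\tag{2.2}$$

We use two standard tools throughout.

- By *Liouville's theorem*, $\mathbb E\Psi(Z_t,\omega)\le C\int\mathbb E\Psi(z,\omega)dz$ for $\Psi\ge0$. Likewise, given $\omega$, the mean number of crossings of a piece of hypersurface before time $T+1$ is at most $C$ times its flux.
- *Mecke's formula* [LP] states that $\mathbb E\sum_{y\in\omega}\Psi(y,\omega)=\rho\sum_q\mu(q)\int\mathbb E\Psi(y,\omega+y)dy$. We often omit the charge of $y$ from the notation.

Split $\omega=\omega_1+\omega_2$ into two independent processes of half the intensity. We call $\omega$ *good* if:

- **(G1)** every ball of radius $\tau$ centred in $\mathbb B$ contains at most $C\varepsilon^{-2\gamma}$ scatterers;
- **(G2)** every cylinder of radius $2d_1$ and length $4\tau/\eta$ centred in $\mathbb B$ contains at most $C$ scatterers;
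- **(G3)** $|\nabla^kF_r|+|\nabla^kF_{>r}|\le Cr^{-1/2-k}$ on $\mathbb B$, for $\tau\le r\le1$ and $k\le2$;
- **(G4)** every ball of radius $d_0$ in $\mathbb B$ contains a point of $\omega_1$.

**Lemma 2.4.** *If $C$ is large, $\omega$ is good with probability at least $1-\varepsilon^{100}$.*

**Proof.** The mean numbers of points in (G1), (G2) and (G4) are $O(\varepsilon^{-2\gamma})$, $O(\varepsilon^{\beta-2\gamma})$ and at least $\varepsilon^{-\gamma/2}$. Poisson tail bounds and a net of polynomial size give these three properties.

For (G3), let $g$ be $K_r$, $K_{>r}$, or a derivative of these by powers of $r\nabla$ and $r\partial_r$. Then $\|g\|_{L^2(\rho dy)}\le C(r|\log\varepsilon|)^{-1/2}$ and $\|g\|_\infty\le C\varepsilon^\gamma r^{-1/2}$. Take $p=|\log\varepsilon|$. By Bernstein's inequality, the corresponding centred Poisson sum has $L^p$ norm at most $C(\sqrt p\,\|g\|_{L^2(\rho dy)}+p\|g\|_\infty)\le Cr^{-1/2}$. Apply Sobolev's inequality on the polynomially many cells of size $r$ in the variables $(x,r)$, and then Markov's inequality. ∎

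The forces averaged below have $L^2$ norms at most $\varepsilon^{-20}$, by Liouville's theorem. Configurations which are not good therefore contribute negligibly, and we discard them without further comment. Properties (G1)–(G4) persist, with other constants, if we add one scatterer or move those in $\mathbb B$ by $O(\varepsilon^{10})$.

Given $\ell\in[\tau,1]$, we denote by $\mathcal D$ any quantity of the form $C(\ell^3/\varepsilon^2)^{C_0}$, with $C_0$ an absolute constant. It absorbs powers of $|\log\varepsilon|$. Put $d(x)=\min(\ell,\operatorname{dist}(x,\omega))$. By (G1) and (G3),
$$|\nabla^kF_r(x)|+|\nabla^kF_{>r}(x)|\le\mathcal D\,\varepsilon\,(r\vee d(x))^{-2-k},\qquad\varepsilon\le r\le\ell,\ k\le2.\tag{2.3}$$

**Lemma 2.5.** *Let $\omega$ be good and let $Y:[0,\ell]\to\mathbb B$ be bi-Lipschitz, with constants independent of $\varepsilon$. Let $b_1\le b_2$ be the distances from the curve to the two nearest scatterers, capped at $\ell$. Put $\Lambda=\varepsilon\ell/(b_1b_2)$, so that $\Lambda\ge\varepsilon/b_1$. Then, for $\varepsilon\le r\le\ell$,*
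$$\int_0^\ell\frac{\varepsilon\,du}{(r\vee d(Y_u))^2}\le\frac{\mathcal D\varepsilon}{r\vee b_1},\qquad\int_0^\ell\frac{\varepsilon|u-u'|\,du'}{(\varepsilon\vee d(Y_{u'}))^2}\le\mathcal D\Lambda\,d(Y_u).$$

**Proof.** Bound $d^{-2}$ by $\ell^{-2}+\sum_j|Y-y_j|^{-2}$, where the sum runs over the at most $\mathcal D$ scatterers at distance $b_j<\ell$ from the curve. This gives the first inequality.

In the second, the term $\ell^{-2}$ contributes at most $\varepsilon\le\Lambda b_1$. Since $|u-u'|\le C|Y_u-y_j|+C|Y_{u'}-y_j|$, the scatterer $y_j$ contributes at most $\mathcal D\varepsilon|Y_u-y_j|/b_j$. This suffices if $d(Y_u)=|Y_u-y_j|$. Otherwise $b_jd(Y_u)\ge b_1b_2$, and we use $|Y_u-y_j|\le C\ell$. ∎

### 2.4 Regular paths and weights.

For a $C^1$ path $X$ on $[0,t]$, with $V=\dot X$, let $\Gamma_t$ be the minimum of the numbers
$$1,\qquad\frac1{\sup|V|},\qquad\frac{\operatorname{dist}(X[0,t],\omega)}\varepsilon,\qquad1-\frac{\Omega_t}{d_1},\qquad\inf\frac{|X_u+hV_u-X_{u'}|}{u-u'+h}.\tag{2.4}$$
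The infimum is over $0\le u'\le u\le t$ and $0<h\le|\log\varepsilon|^{-1/4}$. The number $\Omega_t$ is the least $a$ such that every arc of duration at most $\tau$ lies within $a$ of a union of two lines.

The function $\Gamma_t$ is continuous and nonincreasing in $t$. It is $C/\varepsilon$-Lipschitz in $(X,V)$ for the uniform norm, and in the positions of the scatterers. We call the path *regular* if $\Gamma_t\ge\eta$. With an independent variable $\mathsf u$, uniform on $[1,2]$, set
$$\sigma=T\wedge\inf\{t:\Gamma_t\le\eta\mathsf u\}.$$
The trajectory exists up to time $\sigma$.

Fix a finite family $\mathcal T\subset C_c^\infty(\mathbb R^3\setminus\{0\})$ containing functions equal to $v_1,v_2,v_3$ and $|v|^2$ on $\mathcal K$. Below, $\phi\in\mathcal T$. Fix also a smooth $\vartheta:\mathbb R\to[-1,1]$ with bounded derivatives and $\vartheta(a)=a$ for $|a|\le1/2$. For $R\ge r_2$ put $R^-=\max(R^{5/4},\tau)$.

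**Definition 2.6.** An *$r$-weight at time $t$* is a random variable
$$w=\mathbf 1_{t<\sigma}\,G(Z|_{[0,t]})\prod_{j=1}^m\vartheta(\Xi_j),\qquad m\ge0,$$
where $|G|\le1$, $G$ is $\varepsilon^{-2}$-Lipschitz, and
$$\Xi_j=c_0R_j^{1/2+k}\,a(V_u)\,\partial^kF_{R_j}(X_u+\ell(R_j)V_u).$$
In each factor $u\le t$, $k\in\{0,1\}$, $\partial^kF$ is a component of $\nabla^kF$, and $a$ is a first or second derivative of an element of $\mathcal T$. The scales satisfy $r_2\le R_j\le r_3$, $R_{j+1}\le R_j^-$ and $r\le R_m^-$. The constant $c_0$ is chosen so that $|\Xi_j|\le1/2$ for good $\omega$.

The conditions imply $R_m\ge\ell(r)$. Averaging over $\mathsf u$ and using Liouville's theorem,
$$\mathbb E[w\,\Psi(Z_t,\omega)]=\int_{\mathcal K}dz\;\mathbb E\big[\bar w(Z^\omega,\omega)\Psi(z,\omega)\big].\tag{2.5}$$
Here $Z^\omega$ is the trajectory on $[0,t]$ which *ends* at $z$. The function $\bar w$ is obtained from $w$ by replacing $\mathbf 1_{t<\sigma}$ with $f_0(Z_0)\,\mathbb P_{\mathsf u}(\eta\mathsf u<\Gamma_t)$. It is defined for an arbitrary path and an arbitrary configuration, and vanishes unless the path is regular. Functions of a trajectory are set to zero if the trajectory does not exist.

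## 3. Screening of one scatterer.

In this section $t\le T$ and the end point $z\in\mathcal K$ are fixed.

### 3.1 Stability of the law of the trajectory.

Take a good configuration. Displace each point $y_i$ of $\omega_1$ in $\mathbb B$ by $\varepsilon^{10}\zeta_i$, where the $\zeta_i$ are independent with a fixed smooth, compactly supported density. Let $W$ be a smooth potential with $\|\nabla W\|_{C^2}\le1$. For $0\le\theta\le1$ let $Z^{\zeta,\theta}$ be the trajectory ending at $z$ in the force $F-\theta\nabla W$.

**Proposition 3.1.** *Let $H(Z,\zeta)$ be bounded by a constant, be $\varepsilon^{-20}$-Lipschitz, and vanish unless $Z$ is regular. Then*
$$\big|\mathbb E_\zeta H(Z^{\zeta,1},\zeta)-\mathbb E_\zeta H(Z^{\zeta,0},\zeta)\big|\le\varepsilon^{-C}\|\nabla W\|_{C^2}.$$

**Proof.** Reverse time, so that the initial point is fixed, and write $F$ for the perturbed force. A regular path is bi-Lipschitz, stays at distance $\eta\varepsilon$ from the scatterers and has $\Omega_t\le d_1$. We use only these properties, which are invariant under time reversal.

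*Step 1: short arcs.* Consider an arc of duration at most $\tau$ of a regular trajectory. By (G2), boundedly many scatterers $y_i$ lie within $d_1$ of it. They satisfy $|X_u-y_i|\ge c(\varepsilon+|u-u_i|)$ for suitable times $u_i$. By (2.3),
$$\tau|F_{>d_1}|+\tau^2|\nabla F_{>d_1}|=o(1).\tag{3.1}$$
Hence $|\nabla F(X_u)|\le Ca(u)^2$, where $a(u)=\tau^{-1}+\sum_i(\varepsilon+|u-u_i|)^{-1}$. Note that $|\dot a|\le a^2$.

For a solution of the linearized equation $\ddot p=\nabla F(X)p$, the logarithmic derivative of $a|p|+|\dot p|$ is therefore $O(a)$. Since $\int a\le C|\log\varepsilon|$, the linearized flow along the arc is bounded by $\varepsilon^{-C}$. By Duhamel's formula, so are the first and second derivatives of the flow with respect to the initial point, $\zeta$ and $\theta$. A derivative in $\theta$ gains a factor $\|\nabla W\|_{C^2}$.

*Step 2: multiple shooting.* Divide $[0,t]$ into $M=\lceil t/\tau\rceil$ equal blocks, and let $\varphi_{\zeta,\theta}$ be the flow over one block. Treat the intermediate states $\mathbf z=(z_1,\dots,z_M)$ as independent variables and put
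$$\mathbf c_j(\mathbf z,\zeta,\theta)=z_j-\varphi_{\zeta,\theta}(z_{j-1}).$$
Trajectories are the zeros of $\mathbf c$. Let $D$ be the differential of $\mathbf c$ in $(\mathbf z,\zeta)$. We show in Step 3 that
$$DD^T\ge\varepsilon^C\quad\text{at regular trajectories.}\tag{3.2}$$
Near these points set $U=D^T(DD^T)^{-1}\partial_\theta\mathbf c$. The vector field $\mathcal Y=\partial_\theta-U\cdot\nabla_{\mathbf z,\zeta}$ annihilates $\mathbf c$. By Step 1, at regular trajectories both $|U|$ and $|\operatorname{div}\mathcal Y|$ are at most $\varepsilon^{-C}\|\nabla W\|_{C^2}$. So is the speed, in the uniform norm, at which $\mathcal Y$ moves the trajectory.

The map $(\mathbf z,\zeta,\theta)\mapsto(\mathbf c,\zeta,\theta)$ is triangular with Jacobian one, so it preserves divergences. In the new coordinates $\mathcal Y$ has no $\mathbf c$ component. Its restriction to $\{\mathbf c=0\}$ is thus a vector field in $(\zeta,\theta)$ with the *same* divergence.

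Let $\varpi$ be the density of $\zeta$ and $h=\varpi(\zeta)H(Z^{\zeta,\theta},\zeta)$. This function is Lipschitz and is supported in the compact set of parameters with a regular trajectory. Hence
$$\frac d{d\theta}\int h\,d\zeta=\int(\mathcal Yh+h\operatorname{div}\mathcal Y)\,d\zeta.$$
Since $\int|\nabla\varpi|\le\varepsilon^{-C}$, the proposition follows.

*Step 3: proof of (3.2).* For $M=1$ we have $\partial\mathbf c_1/\partial z_1=\mathrm{Id}$, so let $M\ge2$. To a covector $(\alpha_j)$ associate the solution $p$ of $\ddot p=\nabla F(X)p$ on each block, with $(-\dot p,p)=\alpha_j$ at the end of block $j$. Put $p=0$ after time $t$.

Since $\nabla F$ is symmetric, a variation of the trajectory and of the force satisfies $\frac d{du}(p\cdot\delta V-\dot p\cdot\delta X)=p\cdot\delta F$. So the components of $D^T\alpha$ are, up to signs, the jumps of $(p,\dot p)$ at the ends of the blocks and the vectors $\varepsilon^{10}q_i\nabla\Theta(y_i)$, where
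$$\Theta(y)=\int_0^tp(u)\cdot\nabla\Phi(X_u-y)\,du.$$
Normalize $\sup(|p|+|\dot p|)=1$ and let $e_0$ be the largest of these components. We must show that $e_0\ge\varepsilon^C$.

The velocity $V$ solves the linearized equation. Thus $\mathcal W=\dot p\cdot V-p\cdot\dot V$ is constant on blocks. Summing its jumps gives $|\mathcal W|\le\varepsilon^{-C}e_0$.

Fix a block. It contains an interval $I$ of length $c\tau$ on which the path is at distance more than $d_1$ from all scatterers, so that (3.1) applies to $F$ there. Choose a bounded constant $a_j$ such that $\tilde p=p-a_jV$ is orthogonal to $V$ at the midpoint of $I$. Put $m=\sup_I(|\tilde p|+\tau|\dot{\tilde p}|)$. We claim that for every $n\ge1$
$$m\le\varepsilon^{-C_n}e_0+C_n\tau^{-1}\varepsilon^{\gamma n/6}.\tag{3.3}$$

We may assume $m\ge|\mathcal W|$. On $I$, the velocity is constant up to $o(1)$ and $\tilde p$ is affine up to $o(m)$. Moreover $\tilde p\cdot V=o(m)$, because $(\tilde p\cdot V)^{\cdot}=\mathcal W+2\tilde p\cdot F$. So there are a time $u_*$ in the middle half of $I$ and a unit vector $e\perp V_{u_*}$ with $\tilde p(u_*)\cdot e\ge cm$.

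Put $d_*=\sqrt{d_0\tau}=\tau\varepsilon^{\gamma/6}$ and $y_*=X_{u_*}+d_*e$. Write $\Theta=\Theta_1+\Theta_2$, where $\Theta_1=\int_I\tilde p\cdot\nabla\Phi(X_u-y)du$. The term $a_jV\cdot\nabla\Phi$ is an exact derivative, so $\Theta_2$ involves only points of the path at distance at least $c\tau$ from $y_*$. On $B(y_*,d_*/4)$ we therefore have
$$|\nabla^k\Theta_2|\le C_k\varepsilon^s\tau^{-s-1-k},\qquad|\nabla^k\Theta_1|\le C_km\varepsilon^sd_*^{-s-k}.$$
For an infinite straight line and constant $\tilde p$, the value of $\Theta_1$ at distance $d$ in the direction $e$ is $c_s\varepsilon^s(\tilde p\cdot e)d^{-s}/|V|$, with $c_s>0$. Rescaling by $d_*$ and using dominated convergence, we get
$$|\partial_e^n\Theta_1(y_*)|\ge c_nm\varepsilon^sd_*^{-s-n}.$$

On the other hand, take $C_n$ large. By (G4) and Markov's inequality for polynomials, a polynomial of degree at most $n$ is bounded on $B=B(y_*,C_nd_0)$ by twice its maximum over the points of $\omega_1$ in $B$. Applying this to the Taylor polynomial of $\nabla\Theta$ gives
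$$|\nabla^n\Theta(y_*)|\le C_n\Big(d_0^{1-n}\varepsilon^{-10}e_0+d_0\sup_B|\nabla^{n+1}\Theta|\Big).$$
Since $d_0/d_*\to0$, these inequalities imply (3.3).

Let $\bar m$ be the right side of (3.3). By Step 1, $p-a_jV$ and its derivative are at most $\varepsilon^{-C}\bar m$ on the whole block. The jump conditions then give $|a_j-a_{j+1}|\le\varepsilon^{-C}(\bar m+e_0)$, with $a_{M+1}=0$. Hence $1\le\varepsilon^{-C}(\bar m+e_0)$, with $C$ independent of $n$. Taking $n$ large proves (3.2). ∎

### 3.2 Moving a scatterer at fixed multipole moments.

Let $\kappa=\beta\gamma/4$, $\varepsilon^{2/3-\kappa}\le L\le\varepsilon^{2\kappa}$ and $N=\lfloor\varepsilon^\kappa\rho L^3\rfloor$. Then $N\ge\varepsilon^{-\kappa}$. Fix a point $y_0$, a unit vector $e$ and a charge $q$, and put $B'=B(y_0+3Le,L)$.

We consider functions $H(Z,\omega,y)$, with $y\in B(y_0,L)$, which have the following properties.

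- They are bounded by a constant.
- They vanish unless $Z$ is regular and stays at distance at least $\varepsilon^{-\kappa}L$ from $y_0$.
- For good $\omega$ they are $\varepsilon^{-20}$-Lipschitz in $Z$ and in the positions of the scatterers.

By *scaled derivatives* of $H$ we mean derivatives $L\nabla$ with respect to $y$ and to the scatterers in $B'$, the path being fixed. Put
$$\mathcal U(y)=\mathbb E\,H(Z^{\omega+(y,q)},\omega,y).$$

**Proposition 3.2.** *On $B(y_0,L)$ we have $\mathcal U=\tilde{\mathcal U}+O(\varepsilon^{50})$, where $\tilde{\mathcal U}$ satisfies the following.*

*(a) If the first scaled derivatives of $H$ are bounded by $\theta$, then $L|\nabla\tilde{\mathcal U}|\le C(\theta+N^{-1/2})$.*

*(b) If the scaled derivatives of each order are bounded by constants, then $L^k|\nabla^k\tilde{\mathcal U}|\le C_k$ for all $k$.*

*(c) Let $s=1$. Assume in addition to (b) that the first scaled derivatives are $O(N^{-1/2})$, and that the mixed second ones in two different points are $O(N^{-1})$. Then $|\Delta\tilde{\mathcal U}|\le CN^{-1}L^{-2}+\sup|\Delta_yH|$.*

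**Proof.** Take $y_0$ as origin and $L$ as unit of length. Let $P=(P_1,\dots,P_l)$ be a basis of the polynomials of degree at most $n$ which vanish at $0$. If $s=1$ we use only the harmonic ones. The degree $n$ is chosen below. Fix a charge $q_*$.

The vectors $\partial_iP(\xi)$, $\xi\in B'$, span $\mathbb R^l$. So for some $k$ the map $\mathbf P(\xi)=q_*\sum_{i\le k}P(\xi_i)$ is a submersion at some point of $(B')^k$. Near this point there are local diffeomorphisms $T_m$, smooth in $m\in\mathbb R^l$ for small $m$, with
$$T_0=\mathrm{id},\qquad\mathbf P\circ T_m=\mathbf P-m.$$
Choose a probability density $\pi=\prod_i\pi_i(\xi_i)$ supported near this point, with $\sqrt\pi$ smooth.

By the choice of $N$, the process $\omega_2$ contains $kN$ independent Poisson processes, $N$ with each of the intensities $\varepsilon^{-\kappa/2}\pi_i$ and with charge $q_*$. All of them are nonempty, except with probability smaller than any power of $\varepsilon$. Picking one point from each, we write $\omega=\omega'+\boldsymbol\xi$. Here $\boldsymbol\xi=(\xi^1,\dots,\xi^N)$ has density $\prod_j\pi(\xi^j)$ and is independent of $\omega'\supset\omega_1$.

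Put $m=qP(y)$ and change variables by $\xi^j=T_{m/N}\bar\xi^j$. The configurations $\boldsymbol\xi+y$ and $\bar{\boldsymbol\xi}+y_0$ have the same total charge and the same moments $P$. For $s=1$, recall that the Taylor polynomials of $y\mapsto|x-y|^{-1}$ are harmonic. So in all cases the two forces differ by at most $C_n\varepsilon^{\kappa n-C}$ in $C^2$ outside $B(y_0,\varepsilon^{-\kappa}L/2)$, and likewise the potentials.

Cut off the difference of the potentials inside $B(y_0,\varepsilon^{-\kappa}L)$ and call it $W$. The cutoff does not affect trajectories with $H\ne0$. Independent displacements preserve the law of $\omega_1$. We may therefore condition on everything except the displacements $\zeta$ of Section 3.1 and apply Proposition 3.1. For $n$ large we obtain $\mathcal U(y)=\mathcal V(qP(y),y)+O(\varepsilon^{50})$, where
$$\mathcal V(m,y)=\mathbb E\int H\big(Z^{\omega'+\bar{\boldsymbol\xi}+y_0},\,\omega'+T_{m/N}\bar{\boldsymbol\xi},\,y\big)\prod_{j=1}^N\pi_{m/N}(\bar\xi^j)\,d\bar{\boldsymbol\xi}$$
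and $\pi_m=(\pi\circ T_m)|\det DT_m|$. The trajectory in this formula depends neither on $m$ nor on $y$. Set $\tilde{\mathcal U}(y)=\mathcal V(qP(y),y)$.

Each derivative in $m$ produces $N$ terms with a factor $1/N$. This proves (b). The scores $\partial_m\log\pi_m(\bar\xi^j)$ are independent and centred, with bounded variance. So the first and second derivatives of the product density have $L^1$ norms $O(N^{-1/2})$ and $O(N^{-1})$. This proves (a). Under the hypotheses of (c) it also gives $|\nabla_m^2\mathcal V|+|\nabla_m\nabla_y\mathcal V|\le C/N$. Since $\Delta P=0$, (c) follows. ∎

**Corollary 3.3.** *Let $w$ be a weight at time $t$ with all $R_j\ge L$. Suppose that every regular path ending at $z$ stays at distance $\varepsilon^{-\kappa}L$ from $y_0$. Then $H=\bar w(Z,\omega+y)$ satisfies the derivative bounds in (b) and (c), and $|\Delta_yH|\le C\varepsilon\sum_jR_j^{-7/2}$. Moreover*
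$$\big|\mathbb E\bar w(Z^{\omega+y},\omega+y)-\mathbb E\bar w(Z^\omega,\omega)\big|\le CN^{-1/2},\qquad y\in B(y_0,L).\tag{3.4}$$

**Proof.** A derivative of order $k$ of $\Xi_j$ in one scatterer is $O(\varepsilon R_j^{-3/2-k})$. The scales are lacunary and $\varepsilon L^{-3/2}\le CN^{-1/2}$. This gives the derivative bounds.

By (a), the first term in (3.4) oscillates by $O(N^{-1/2})$ on $B(y_0,L)$. By Mecke's formula its average is $\mathbb E[\bar w\,\mathsf n]/\mathbb E\mathsf n$, where $\mathsf n$ counts the scatterers of charge $q$ in that ball. This equals $\mathbb E\bar w+O(N^{-1/2})$. ∎

## 4. Close encounters.

In this section we treat $F_{<r_1}$. Put $\beta_s=1$ for $s>1$, and $\beta_1=\beta$.

### 4.1 The two-body problem.

Let $Y$ be an orbit in the force $qK$, with incoming velocity $v$, impact vector $b$, and pericentre at time $0$. We take $|v|$ bounded above and below, and $|b|\ge\varepsilon$ if $q<0$. We recall from [LL] that $Y\wedge\dot Y=b\wedge v$ and
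$$|Y_u|\ge c(\varepsilon+|b|+|u|),\qquad|\dot Y_u-v|\le C\Big(\frac\varepsilon{\varepsilon+|b|+\max(-u,0)}\Big)^s.\tag{4.1}$$
The outgoing velocity $v'=v'(v,b/\varepsilon,q)$ is Lipschitz in $(v,b/\varepsilon)$. Define
$$h(v,b,q)=\chi(b/r_1)\Big[\phi(v')-\phi(v)-q\nabla\phi(v)\cdot\int_{\mathbb R}K_{>r_1}(b+uv)\,du\Big].$$

**Lemma 4.1.** *For $|b|\le4r_1$,*
$$\Big|\int_{\mathbb R}qK_{<r_1}(Y_u)\cdot\nabla\phi(\dot Y_u)\,du-h(v,b,q)\Big|\le C\Big(\frac\varepsilon{r_1}\Big)^s\frac\varepsilon{\varepsilon+|b|}.\tag{4.2}$$
*Moreover $\rho\int_{v^\perp}h\,db$ is bounded for each $q$, and $\rho|v|\sum_q\mu(q)\int_{v^\perp}h\,db\to\beta_s\mathcal L\phi(v)$ uniformly on $\mathcal K$.*

**Proof.** With $K$ in place of $K_{<r_1}$ the integral equals $\phi(v')-\phi(v)$. So we must compare the integral of $K_{>r_1}$ along $Y$ with its integral along the line $b+uv$. Both are $O((\varepsilon/r_1)^s)$, which suffices for $|b|\le C\varepsilon$.

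For larger $b$, (4.1) and the conservation of angular momentum give $|\dot Y-v|\le C\varepsilon/|b|$ and $|\Pi_vY-b|\le C|Y|\varepsilon/|b|$. Parametrizing the orbit by $Y\cdot v/|v|^2$, we gain the factor $\varepsilon/|b|$. For $|b|\ge r_1$ the same comparison applies to $K_{<r_1}$, which vanishes on the line. So the cutoff $\chi$ is harmless.

The last term in $h$ is odd in $b$. If $\theta$ is the deflection angle, the azimuthal mean of $\phi(v')-\phi(v)$ is $\frac14\theta^2|v|^2\Delta_{v_\perp}\phi+O(\theta^3)$. For $s>1$ we have $\theta\le C(\varepsilon/|b|)^s$, and dominated convergence applies. For $s=1$, Rutherford's formula $\tan(\theta/2)=|q|\varepsilon/(|b||v|^2)$ gives
$$\rho|v|\int h\,db=2\pi q^2\rho\varepsilon^2\log(r_1/\varepsilon)\,|v|^{-1}\Delta_{v_\perp}\phi+o(1).\qquad∎$$

### 4.2 Encounters of the true trajectory.

Use the grid $t_j=j\delta$, where $\delta\sim\varepsilon^{2/3-4\beta}$ and $T/\delta$ is an integer. Put $d_2=\varepsilon^{0.68}$. Given a scatterer $y$, let $\tilde F$ be the field $F_{>d_2}$ of $\omega\setminus\{y\}$. By (2.3),
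$$|\tilde F|\le\varepsilon^{-0.361},\qquad|\nabla\tilde F|\le\varepsilon^{-1.05}.\tag{4.3}$$

An *encounter* of radius $a\in\{3r_1,\varepsilon^{0.99}\}$ is a time $t_e\le T+1$ at which $X$ enters a ball $B(y,a)$, $y\in\omega$, with $Z_{t_e}\in\mathcal K$. The mean number of such balls containing $X_0$ tends to zero, and we disregard this case. Let $y+Y$ be the two-body orbit with the same state at time $t_e$. The encounter is *clean* if no other scatterer is within $3d_2$ of $y+Y([t_e-\delta,t_e])$. By the flux bound and Mecke's formula, the mean number of encounters which are not clean is at most $C\rho a^2\cdot\rho\delta d_2^2\to0$.

Follow a clean encounter backwards. As long as $|X-y-Y|\le\min(d_2,|Y|/2)$, the acceleration of this difference is at most
$$\varepsilon^{-0.361}+C\varepsilon(a+|t-t_e|)^{-3}|X-y-Y|.$$
Since $\int_0^\infty\varepsilon u(a+u)^{-3}du=o(1)$, a continuity argument gives
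$$|V-\dot Y|\le\varepsilon^{0.305}\quad\text{on }[t_e-\delta,t_e].\tag{4.4}$$
In particular the particle stays at distance $2d_2$ from the other scatterers during this time.

Take $a=\varepsilon^{0.99}$. With probability tending to one, no arc of duration $\delta$ before time $\sigma$ comes within $\varepsilon^{0.99}$ of two scatterers. By (2.3) and Lemma 2.5 we then have
$$\int_I|F_{>r_1}(X_t)|\,dt\le C\varepsilon/r_1+\varepsilon^{0.01-C\beta}\le C\varepsilon^\beta\qquad(I\subset[0,\sigma],\ |I|\le\delta).\tag{4.5}$$

From now on $a=3r_1$. An encounter is *ordinary* if it is clean, if $t_e$ is at distance more than $2\tau$ from the grid and, when $s=1$, if $|Y\wedge\dot Y|\ge\varepsilon|\log\varepsilon|^{1/4}$. The last two conditions exclude on average $O(\rho r_1^2\tau/\delta)$ and $O(|\log\varepsilon|^{-1/2})$ encounters. So the mean number of encounters which are not ordinary tends to zero. A grid interval contains at most one ordinary encounter.

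We say that an ordinary encounter *ends* at time $t_e+Cr_1$, with $C$ such that $|Y|>4r_1$ by then. The Gronwall argument of Step 1 in Section 3.1 amplifies errors by at most $(r_1/\varepsilon)^C$ during this time, where $C$ does not depend on $\beta$. For $\beta$ small, (4.3) gives
$$|V-\dot Y|+\varepsilon^{-1}|X-y-Y|\le\varepsilon^{1/2}\quad\text{during the encounter.}\tag{4.6}$$

Suppose that $\omega$ is good and that the grid interval $(t_j,t_{j+1}]$ containing $\sigma$ has an ordinary encounter ending after $\sigma$. In that case let $\bar\sigma$ be its end. Otherwise put $\bar\sigma=\sigma$. By (4.1), (4.3), (4.4) and (4.6),
$$\int_\sigma^{\bar\sigma}|F_{>r_1}(X_t)|\,dt=o(1),\qquad\int_\sigma^{\bar\sigma}|F_{<r_1}(X_t)|\,dt\le C.\tag{4.7}$$

### 4.3 The collision term.

Put $\mathcal H_j=\int_{t_j}^{t_{j+1}}\mathbf 1_{t<\bar\sigma}\nabla\phi(V_t)\cdot F_{<r_1}(X_t)\,dt$.

**Proposition 4.2.** *Uniformly in the $r_1$-weights $w_j$ at the times $t_j$,*
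$$\sum_j\big|\mathbb E\big[w_j\big(\mathcal H_j-\delta\beta_s\mathcal L\phi(V_{t_j})\big)\big]\big|\to0.$$

**Proof.** Let $t_j<\sigma$, $(x,v)=Z_{t_j}$ and $x_u=x+uv$. For a scatterer $y$ with $u_y=(y-x)\cdot v/|v|^2\in[\tau,\delta]$, define the predicted impact vector
$$b_y=\Pi_v(x+\Delta_{u_y}-y),\qquad\Delta_u=\int_0^u(u-u')\tilde F(x_{u'})\,du'.$$
The function $\Delta_u$ depends only on $\omega\setminus\{y\}$, and $|\Delta_u|\le\varepsilon^{0.97}$. Put $\mathcal H_j'=\sum_yh(v,b_y,q)$.

*Step 1: $\mathbb E\sum_j\mathbf 1_{t_j<\sigma}|\mathcal H_j-\mathcal H_j'|\to0$.* Consider an ordinary encounter with $y$ in $(t_j,t_{j+1})$. By (4.1) and (4.4), $v$ is within $\varepsilon^{0.3}$ of the incoming velocity of $Y$. Also $|X_{t_j+u}-x_u|\le\varepsilon^{0.97}$ until time $t_e$. Hence $X_{t_j+u}-y=(u-u_y)v+O(\varepsilon^{0.97})$.

The derivative of $(X-y)\wedge V$ is $(X-y)\wedge\tilde F(X)$. Integrating and using (4.3), we find at time $t_e$
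$$(X-y)\wedge V=(x-y)\wedge v+\Delta_{u_y}\wedge v+O(\varepsilon^{1.2})=b_y\wedge v+O(\varepsilon^{1.2}).\tag{4.8}$$
So the impact vector of $Y$ is $b_y+O(\varepsilon^{1.2})$, and $|b_y|\le4r_1$. By (4.6), the encounter contributes $h(v,b_y,q)$ to $\mathcal H_j$, up to the error in (4.2) and $O(\varepsilon^{0.2})$. In Mecke's formula $b_y$ is distributed according to Lebesgue measure. The mean of the sum of all these errors is therefore at most
$$C\rho\varepsilon^2(\varepsilon/r_1)^{s-1}+C\rho r_1^2\varepsilon^{0.2}\to0.$$

Conversely, let $|b_y|\le2r_1$, and suppose that no other scatterer is within $3d_2$ of the segment $\{x_u:0\le u\le\delta\}$. The mean number of pairs $(j,y)$ violating this assumption is $O(\rho r_1^2\cdot\rho\delta d_2^2)\to0$. Follow the particle until it enters $B(y,3r_1)$ or reaches the plane $(X-y)\cdot v=0$. Until then a continuity argument gives $|V-v|\le C\varepsilon/|X-y|+\varepsilon^{0.305}$ and $|X_{t_j+u}-x_u|\le\varepsilon^{0.97}$. So (4.8) holds at that time. Since $|b_y|\le2r_1$, the particle cannot be on the plane and outside the ball. Thus $y$ produces an encounter.

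Finally, an encounter which is not ordinary contributes $O(1)$ to both sums, because the path is regular before $\sigma$. The mean number of these tends to zero.

*Step 2: the mean of $w_j\mathcal H_j'$.* Use (2.5) and Mecke's formula, with $y=x_u+\xi$ and $\xi\perp v$. For fixed $z$ and $q$ we get
$$\rho|v|\int_\tau^\delta du\int_{|\xi|\le2\varepsilon^{0.97}}d\xi\;\mathbb E\big[\bar w_j(Z^{\omega+y},\omega+y)\,h(v,\Pi_v\Delta_u(\omega)-\xi,q)\big].$$
For fixed $u$ and $\xi$, apply Proposition 3.2(a) with $y_0=x_u$, $L=d_0$ and $e\perp v$, regarding the factor $h$ as a function of $\omega$ alone. By (2.4), regular paths stay at distance $\eta\tau$ from $y_0$. Since $B'$ is at distance $2L$ from the line, the first scaled derivatives of $h$ are $O(\delta^2/L^2)$.

We may therefore replace $y$ by $x_u$ in $\bar w_j$, with a total error
$$C\delta\cdot\rho\varepsilon^{1.94}\cdot(\delta/L)^2\varepsilon^{0.97}/L\le\delta\varepsilon^{0.2}.$$
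The integral in $\xi$ now equals $\int h\,db$, whatever the value of $\Delta_u$. We conclude by (3.4) and Lemma 4.1. ∎

**Corollary 4.3.** *For $r_1$-weights $w_t$ at the times $t$, and $0\le u\le1$,*
$$\int_0^Tdt\,\Big|\mathbb E\Big[w_t\int_t^{t+u}\mathbf 1_{t'<\sigma}\nabla\phi(V_{t'})\cdot F_{<r_1}(X_{t'})\,dt'\Big]\Big|\le C(u+\delta\varepsilon^{-\beta}).$$

**Proof.** By Liouville's theorem, $\mathbb E[\mathbf 1_{t<\sigma}|F_{<r_1}(X_t)|]\le C\rho\varepsilon r_1\le C\varepsilon^{-\beta}$. This bounds the two incomplete grid intervals. Each complete one occurs for a set of $t$ of measure at most $u$. Now use Proposition 4.2 and (4.7). ∎

## 5. Distant interactions.

If $s>2$, then $\mathbb E|F_{>r_1}(x)|\le C(\varepsilon/r_1)^{s-2}\to0$, and nothing more is needed. So let $s\le2$. Since
$$\mathbb E|F_{>r_3}(x)|^2\le C\rho\varepsilon^{2s}r_3^{1-2s}\to0,\tag{5.1}$$
only the scales $r_1\le r\le r_3$ matter. Put $\nu=\rho\varepsilon^2/\lambda$ if $s=1$, and $\nu=0$ if $s>1$. Then $\nu\log(r_3/r_1)\to1-\beta_s$. Write $\ell=\ell(r)$ and define
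$$\mathcal E(r)=\sup\int_0^T\Big|\mathbb E\Big[w_t\big(\mathbf 1_{t+\ell<\sigma}\nabla\phi(V_{t+\ell})\cdot F_r(X_{t+\ell})-\nu\mathcal L\phi(V_t)\big)\Big]\Big|\,dt.$$
The supremum is over $\phi\in\mathcal T$ and over measurable families of $r$-weights $w_t$ at the times $t$.

**Proposition 5.1.** *There is $c_1>0$ such that $\mathcal E(r)\le Cr^{c_1}$ for $r_1\le r\le r_3$.*

We compare the force with its expansion along the line $x_u=x+uv$, where $z=(x,v)$. Put $r^*=\varepsilon$ for $r\le r_2$ and $r^*=r^-$ for $r>r_2$. Set
$$\mathcal M[g]=\int_0^\ell g(u)\cdot\big[\nabla^2\phi(v)F_r(x_\ell)+(\ell-u)\nabla F_r(x_\ell)\nabla\phi(v)\big]du,$$
$$\mathcal B_r(z)=\nabla\phi(v)\cdot F_r(x_\ell)+\mathcal M[F_{>r^*}(x_\cdot)].$$

### 5.1 The mean of the expansion.

**Lemma 5.2.** *For every $r$-weight $w$ at time $t$, $\ |\mathbb E[w(\mathcal B_r(Z_t)-\nu\mathcal L\phi(V_t))]|\le Cr^c$.*

**Proof.** Use (2.5) and fix $z$. Then $\mathcal B_r(z)$ is a linear combination, with bounded coefficients, of terms $\Xi(\omega)\sum_{y\in\omega}q\,k(y)$. Here $k$ is a component of $K_r(x_\ell-\cdot)$ or of $r\nabla K_r(x_\ell-\cdot)$. The factor $\Xi$ is $1$ or a component of
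$$\int_0^\ell F_{>r^*}(x_u)\,du\qquad\text{or}\qquad\frac1r\int_0^\ell(\ell-u)F_{>r^*}(x_u)\,du.$$
Write $\Xi(\omega+y)=\Xi(\omega)+qk'(y)$. For each $q$, Mecke's formula gives two terms:
$$\rho q\int k(y)\,\mathbb E\big[\bar w(Z^{\omega+y},\omega+y)\,\Xi(\omega)\big]dy+\rho q^2\int k(y)k'(y)\,\mathbb E\bar w(Z^{\omega+y},\omega+y)\,dy.\tag{5.2}$$
By (2.4), regular paths stay at distance $\eta\ell$ from $x_\ell$. When we apply Proposition 3.2, we choose $e$ so that $B'$ is at distance at least $2L$ from the line. The scaled derivatives of $\Xi$ are then $O(\varepsilon\ell/(rL))$.

*The first term, for $r\le\varepsilon^\beta$.* Take $y_0=x_\ell$ and $L=\max(r,\varepsilon^{2/3})^{1-\gamma/2}$. Both $r/L$ and $L/\ell$ are at most $\varepsilon^{2\kappa}$. For good $\omega$ we have $\Xi=\varepsilon^{-2}\vartheta(\varepsilon^2\Xi)$. By Proposition 3.2(b), on the support of $k$ the expectation is within $C\varepsilon^{-2}(\varepsilon^{2\kappa n_0}+\varepsilon^{50})$ of a polynomial of degree less than $n_0$. The function $k$ is orthogonal to such polynomials, so the term is $O(\varepsilon)$.

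*The first term, for $r>\varepsilon^\beta$.* Now $s=1$. For good $\omega$, (G3) gives $|\Xi|\le C\ell^2r^{-1}r^{-5/8}\le1/2$, unless $\Xi=1$. So we may replace $\Xi$ by $\vartheta(\Xi)$ in the nonconstant cases.

Put $g=|\cdot|^{-1}*\psi$. Since $\int\psi=0$, Newton's theorem shows that $g$ is supported in the unit ball. As $\Delta g=-4\pi\psi$, we have $k=\Delta\tilde k$, with $\tilde k$ supported in $B(x_\ell,r)$ and $\|\tilde k\|_{L^1}\le C\varepsilon r^3$.

Split $\tilde k$ by a partition of unity on balls of radius $L=\varepsilon^{2\beta}$, and apply Proposition 3.2(c) on each ball. All scales in $w$ are at least $r^{4/5}$. By Corollary 3.3 the term is at most
$$C\rho\varepsilon r^3\big(N^{-1}L^{-2}+\varepsilon r^{-14/5}\big)+O(\varepsilon)\le Cr^{1/5}.$$

*The second term.* We have $\rho\int|kk'|\le C\rho\varepsilon^2\int_0^\ell(u+r)^{-1}du\le C|\log\varepsilon|$. By (3.4) we may remove $y$ from $\bar w$, with an error $O(\varepsilon^c)$. What remains is $\mathbb E\bar w\cdot\mathbb E\mathcal B_r(z)$.

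The covariance of $F_{>r^*}$ and $F_r$ is $-\rho m_2\nabla^2(\Phi_{>r^*}*\Phi_r)$. Hence
$$\mathbb E\mathcal B_r(z)=\operatorname{div}_v\big(\mathsf A(v)\nabla\phi\big),\qquad\mathsf A(v)=-\rho m_2\int_0^\ell\nabla^2(\Phi_{>r^*}*\Phi_r)(uv)\,du.$$
Replacing $\Phi_{>r^*}$ by $\Phi$ changes $\mathsf A$ and $\nabla\mathsf A$ by $O((r^*/r)^{3-s})=O(r^c)$. After this replacement, for $s>1$ both are $O((\varepsilon/r)^{2s-2})=O(r^c)$ by scaling.

For $s=1$ we have $-g'(u)=4\pi u^{-2}\int_0^u\psi(t)t^2dt$. Therefore
$$\mathsf A(v)=\rho\varepsilon^2m_2\frac{\Pi_v}{|v|}\int_0^\infty\frac{-g'(u)}u\,du=2\pi\rho\varepsilon^2m_2\frac{\Pi_v}{|v|},$$
and $\operatorname{div}_v(\mathsf A\nabla\phi)=\nu\mathcal L\phi$. ∎

### 5.2 The scales $r\le r_2$.

In this range $\mathcal D\le\varepsilon^{-C\beta}$ and $\mathcal D\varepsilon/r\le\varepsilon^{\beta/2}$.

**Lemma 5.3.** *Let $r_1\le r\le r_2$. For every random time $S\le T$ and every $0\le u\le\ell$,*
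$$\mathbb E\int_S^{S+\ell}\mathbf 1_{\mathcal K}(Z_t)|F_r(X_t)|\,dt\le\mathcal D\varepsilon/r,\qquad\mathbb E\big[\mathbf 1_{t+u<\sigma}|V_{t+u}-V_t|\,|F_r(X_{t+u})|\big]\le\mathcal D,\tag{5.3}$$
$$\int_0^T\mathbb E\big|\mathbf 1_{t+\ell<\sigma}\nabla\phi(V_{t+\ell})\cdot F_r(X_{t+\ell})-\mathbf 1_{t<\sigma}\mathcal B_r(Z_t)\big|\,dt\le\mathcal D\varepsilon/r.\tag{5.4}$$

**Proof.** *A static estimate.* Fix a segment of duration $\ell$, and let $\Lambda$ be as in Lemma 2.5. Let $\iota$ indicate that some scatterer is within $2r$ of a given end point. We claim that
$$\mathbb P(\iota=1,\ \Lambda>a)\le\mathcal D\rho r^3(\varepsilon/r)^2a^{-2}\log(2+a).$$
This is trivial for $a\le\varepsilon/r$. Otherwise use Mecke's formula to add a uniform point in the ball of radius $2r$, which gives the factor $\rho r^3$. The distance $b$ of this point from the segment has density at most $Cb/r^2$. The distances of the other scatterers have intensity at most $\mathcal Db/\ell^2$. If $\Lambda>a$, then one distance is below $\varepsilon/a$, or two have a product below $\varepsilon\ell/a$. Integration proves the claim. Consequently
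$$\varepsilon r^{-2}\,\mathbb E[\iota\min(\Lambda,\Lambda^2)]\le\mathcal D\varepsilon/r,\qquad\varepsilon r^{-2}\,\mathbb E[\iota\min(1,\Lambda)]\le\mathcal D.\tag{5.5}$$
At the end point, $|F_r|+r|\nabla F_r|\le\mathcal D\varepsilon r^{-2}\iota$.

*The trajectory.* For the arc $X|_{[t,t+\ell]}$, let $\Lambda^+$ refer to the forward tangent segment $x_u$ from $Z_t$, and $\Lambda^-$ to the backward tangent segment from $Z_{t+\ell}$.

Suppose $\Lambda^+\le1/\mathcal D$ for a sufficiently large $\mathcal D$. By (2.3), Lemma 2.5 and a continuity argument,
$$|V_{t+u}-v|+|X_{t+u}-x_u|/d(x_u)\le\mathcal D\Lambda^+.\tag{5.6}$$
Hence $|F(X_{t+u})-F_{>\varepsilon}(x_u)|\le\mathcal D\Lambda^+\varepsilon d(x_u)^{-2}$. Using Lemma 2.5 again and Taylor's formula,
$$|\nabla\phi(V_{t+\ell})\cdot F_r(X_{t+\ell})-\mathcal B_r(Z_t)|\le\mathcal D\varepsilon r^{-2}\iota\,(\Lambda^+)^2,\tag{5.7}$$
where $\iota$ refers to $x_\ell$.

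Call the time $t+\ell$ *calm* if $\Lambda^-\le1/\mathcal D$, for a still larger $\mathcal D$. Then the backward version of (5.6) holds. So the true arc is bi-Lipschitz, and its parameter $\Lambda$ is comparable to $\Lambda^-$. Lemma 2.5, applied to the true arc, gives $|X_{t+u}-x_u|\le d(X_{t+u})/2$. Thus $\Lambda^+\le C\Lambda^-$, and (5.7) applies.

*Conclusion.* By Liouville's theorem and (5.5), the times in $[0,T+1]$ which are not calm contribute at most $\mathcal D\varepsilon/r$ to $\mathbb E\int\mathbf 1_{\mathcal K}|F_r|\,dt$. Over the interval of length $\ell$ preceding a calm time, $\int|F_r|\le\mathcal D\varepsilon/r$ by Lemma 2.5. This proves the first bound in (5.3). The second follows from the backward version of (5.6) and from (5.5).

In (5.4), when $\Lambda^+$ is small use (5.7) and (5.5), together with (5.3) at $S=\sigma$ for the times $t<\sigma\le t+\ell$. Otherwise $t+\ell$ is not calm, which takes care of the first term. For the second, Lemma 2.5 gives $|\mathcal B_r|\le\mathcal D\varepsilon r^{-2}\iota(1+\Lambda^+)$, and (5.5) applies again. ∎

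Lemmas 5.2 and 5.3 prove Proposition 5.1 for $r\le r_2$.

### 5.3 The scales $r>r_2$.

We bound $\mathcal E$ and the increments of the velocity together. For a small $c_1>0$ put
$$a(h)^2=\sup_{u\le h}\int_0^T\mathbb E|V_{(t+u)\wedge\sigma}-V_{t\wedge\sigma}|^2dt,\qquad A=\sup_{\tau\le h\le\ell(r_3)}\frac{a(h)^2}{h^{0.9}},\qquad B=\sup_{r_1\le r\le r_3}\frac{\mathcal E(r)}{r^{c_1}}.$$
Both $A$ and $B$ are finite for each $\varepsilon$. Put $E=1+Br_3^{c_1}$, so that $\int_{r_1}^{r_3}(Br^{c_1}+\nu)\,dr/r\le CE$.

*Step 1: $A\le CE$.* Let $\tau\le h\le\ell(r_3)$ and $h'\le h$. Write
$$|V_{(t+h')\wedge\sigma}-V_{t\wedge\sigma}|^2=2\int_0^{h'}\mathbf 1_{t+u<\sigma}(V_{t+u}-V_t)\cdot F(X_{t+u})\,du,$$
take the mean, integrate in $t$, and decompose $F$. The components of $V_t$ are constant multiples of admissible factors $G$ in Definition 2.6. The contributions are as follows.

- The field $F_{<r_1}$ gives at most $C(h+\delta\varepsilon^{-\beta})\le Ch^{0.9}$, by Corollary 4.3.
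- The fields $F_r$ at times $u\ge\ell(r)$ give at most $ChE$, by the definition of $\mathcal E$.
- The fields $F_r$ with $r\le r_2$ at times $u<\ell(r)$ give at most $\varepsilon^{2/3-C\beta}\le h^{0.9}$, by (5.3).
- A scale $r>r_2$ at times $u<\ell(r)$ gives at most $Cm\,a(m)r^{-1/2}$ by (G3), where $m=\min(h,\ell(r))$. The field $F_{>r_3}$ gives at most $Ch\,a(h)r_3^{-1/2}$. The total of these terms is at most $C\sqrt A\,h^{1.45-1/(2-2\gamma)}\le C\sqrt A\,h^{0.9}$.

Thus $A\le C(E+\sqrt A)$, which proves the claim.

*Step 2: $B\le C(A+E)$.* Let $r>r_2$ and $(x,v)=Z_t$. We measure errors in the norm $\int_0^T\mathbb E[\mathbf 1_{t<\sigma}|\cdot|]\,dt$. By Taylor's formula and (G3),
$$\mathbf 1_{t+\ell<\sigma}\nabla\phi(V_{t+\ell})\cdot F_r(X_{t+\ell})=\nabla\phi(v)\cdot F_r(x_\ell)+\mathcal M\big[\mathbf 1_{t+\cdot<\sigma}F(X_{t+\cdot})\big],$$
up to an error $Cr^{-1/2}(\ell/r)^2(a(\ell)^2+\ell)\le Cr^{1/3}(1+A)$. The term $\ell$ accounts for the times $t<\sigma\le t+\ell$.

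Split $F=F_{>r^-}+F_{<r^-}$ inside $\mathcal M$. In the first part, replace the trajectory by the line and drop the indicator. This yields $\mathcal B_r(Z_t)$. Since $r^-\ge r^{5/4}$, (G3) bounds the error by
$$Cr^{-1/2-\gamma}\ell^2\big[(r^-)^{-3/2}a(\ell)+(r^-)^{-1/2}\big]\le Cr^{1/20}(1+A).$$

Now multiply the second part by $w_t$. Use $\int_0^\ell(\ell-u)g\,du=\int_0^\ell du\int_0^ug$. We obtain a superposition, of total mass $Cr^{-1/2-\gamma}$, of components of
$$w_t\,\vartheta(\Xi)\int_0^u\mathbf 1_{t+u'<\sigma}F_{<r^-}(X_{t+u'})\,du',\qquad u\le\ell.$$
Here $\Xi$ is a factor of scale $r$ as in Definition 2.6. The product $w_t\vartheta(\Xi)$ is an $r'$-weight for every $r'\le r^-$. After multiplication by $\mathbf 1_{t'<\sigma}$ it is also one at any later time $t'$.

We use Corollary 4.3 for $F_{<r_1}$. For $F_{r'}$ we use (2.2) when $u'<\ell(r')$, and the definition of $\mathcal E(r')$ when $u'\ge\ell(r')$. So the second part contributes to $\mathcal E(r)$ at most
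$$Cr^{-1/2-\gamma}\big[\ell E+\delta\varepsilon^{-\beta}+(r^-)^{1/2-\gamma}\big]\le Cr^cE.$$
Together with Lemma 5.2, this proves the claim if $c_1$ is small.

The two steps give $B\le C(1+Br_3^{c_1})$. Since $r_3\to0$, we get $B\le C$. This proves Proposition 5.1. ∎

## 6. Proof of Theorem 2.1.

### 6.1 The martingale problem.

Let $\mathsf g_j$ be independent standard Gaussian vectors in $\mathbb R^6$, and put $O_j=Z_{t_j\wedge\bar\sigma}+\varepsilon\mathsf g_j$. Let $t_J$ be the first grid time with $t_J\ge\sigma$.

For $j<J$ and $t_j\le t<t_{j+1}$, let $\hat V_t$ be the velocity component of $O_j$. From time $t_J$ on, let $\hat V$ follow the Markov process with generator $\mathcal L$, started from the velocity component of $O_J$. Let $\hat X_t=\hat X_0+\int_0^t\hat V$, where $\hat X_0$ is the position component of $O_0$. We use the filtration generated by $\hat Z=(\hat X,\hat V)$ and $\mathbf 1_{t_J\le t}$.

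By Section 4.2, the following holds with probability tending to one.

**(P)** In a grid interval without encounter, $V_{\cdot\wedge\bar\sigma}$ varies by $o(1)$. In the other grid intervals it stays within $o(1)$ of the set of velocities of a two-body orbit. The asymptotic velocities of this orbit are within $o(1)$ of the values at the two grid times. If $s=1$, the variation is $o(1)$ in all intervals.

**Lemma 6.1.** *Let $\phi\in C_c^\infty(\mathbb R^3\setminus\{0\})$. Uniformly in the stopping times $S\le S'\le T+1$, and in the variables $|g|\le1$ measurable at time $S$,*
$$\mathbb E\Big[g\Big(\phi(\hat V_{S'})-\phi(\hat V_S)-\int_S^{S'}\mathcal L\phi(\hat V_t)\,dt\Big)\Big]\to0.$$

**Proof.** Include $\phi$ in $\mathcal T$. The part after $t_J$ vanishes by optional stopping. Before $t_J$ the filtration is constant between grid times. So we may assume that $S\le S'\le t_J$ are grid times.

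On $\{t<\sigma\}$, the variable $g\mathbf 1_{S\le t<S'}$ is a function of the $O_j$ with $t_j\le t$. Averaging over the $\mathsf g_j$ makes it a function of the path with Lipschitz constant $C/(\delta\varepsilon)\le\varepsilon^{-2}$. We obtain weights $w_t$ with $m=0$. By (4.7),
$$\mathbb E\big[g(\phi(\hat V_{S'})-\phi(\hat V_S))\big]=\sum_j\mathbb E[w_{t_j}\mathcal H_j]+\int_0^T\mathbb E\big[w_t\nabla\phi(V_t)\cdot F_{>r_1}(X_t)\big]dt+o(1).$$
Proposition 4.2 applies to the sum and produces $\beta_s\mathcal L$. For $s>2$ the integral is negligible.

For $s\le2$ we discard $F_{>r_3}$ by (5.1). For each remaining scale we shift the interval $[S,S']$ by $\ell(r)$. This costs $O(r^c)$, by (5.3) if $r\le r_2$ and by (G3) otherwise. Proposition 5.1 then shows that the integral equals
$$(1-\beta_s)\int_0^T\mathbb E[w_t\mathcal L\phi(V_t)]\,dt+o(1).$$
The coefficient vanishes unless $s=1$, and in that case (P) allows us to replace $V$ by $\hat V$. ∎

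The operator $\mathcal L$ annihilates radial functions. Lemma 6.1, applied at an exit time, shows that $\hat V$ stays in a fixed compact subset of $\mathbb R^3\setminus\{0\}$ with probability tending to one. Applied to $\phi$ and $\phi^2$, it gives
$$\mathbb E|\phi(\hat V_{S+h})-\phi(\hat V_S)|^2\le Ch+o(1).$$
By Aldous's criterion [EK], $\hat V$ is tight in the Skorokhod space. By the lemma, every limit solves the martingale problem for $\mathcal L$, in a filtration containing the initial position.

This problem has a unique solution. Indeed the speed is conserved, and on each sphere the spherical harmonics are eigenfunctions of $\mathcal L$, which determines the conditional laws. Hence $\hat Z\to Z^*$ in law.

The mean number of encounters is $O(\varepsilon^{-2\beta})$. So (P) also gives $\sup_{t\le\sigma}|X_t-\hat X_t|\to0$ in probability.

### 6.2 Removal of the stopping time.

**Lemma 6.2.** *Almost surely $X^*$ is injective, and $V^*_t\ne-V^*_{t-}$ for all $t$.*

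**Proof.** Let $s=1$ and fix rational times $t<t'$. By Hörmander's theorem, $X^*_{t'}$ has a density conditionally on $V^*_{t'}$ and on the path up to time $t$. The later increments depend on this past only through $V^*_{t'}$. The difference set of two Lipschitz curves is Lebesgue null in $\mathbb R^3$. So the path after $t'$ almost surely misses the path before $t$.

Let $s>1$. The jump times are dense, and the velocity after a jump has a density on the sphere. The latter fact proves the second claim. Suppose that $X^*_a=X^*_{a'}$ with $a<a'$. Then there is a jump time $t\in(a,a')$ such that $|V^*_u-V^*_{t-}|\le|V^*_{t-}|/4$ on $[a,t)$.

Fix one of the countably many jump times, and condition on the path before it. Consider the maximal arc before $t$ with the above property, and remove a neighbourhood of $t$. On this arc the distance to $X^*_t$ is a bi-Lipschitz function of time. The law of the future curve is absolutely continuous with respect to that of an independent Lipschitz curve rotated uniformly about $X^*_t$.

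Cut both curves into pieces of duration $\alpha$. By comparing distances to $X^*_t$, each of the $O(1/\alpha)$ future pieces can meet only $O(1)$ past pieces. It does so with probability $O(\alpha^2)$ under the rotation. Letting $\alpha\to0$ shows that the curves are almost surely disjoint. ∎

By Skorokhod's representation we may assume, along subsequences, that the convergences of Section 6.1 hold almost surely and that (P) and (4.5) eventually hold. We claim that
$$\liminf_{\varepsilon\to0}\Gamma_\sigma\ge\Gamma^*>0,\tag{6.1}$$
where $\Gamma^*$ is a function of $Z^*$ which does not depend on $\eta$.

By (P), the speed is at most $|V_0^*|+o(1)$. By (4.6), the distance to the scatterers is at least $c\varepsilon$, with $c$ depending only on $|V_0^*|$, $s$ and $\mu$. By (4.5), $\Omega_\sigma\le C\varepsilon^\beta\tau+Cr_1=o(d_1)$. It remains to bound the last term in (2.4).

For $t\le T$ let $e_t$ be the direction of $V^*_{t-}+V^*_t$. On a repulsive two-body orbit, the component of the velocity along the bisector of the asymptotic velocities is smallest at the pericentre. There it is bounded below if the deflection angle is bounded away from $\pi$. So (P) and the convergence in the Skorokhod space give $V_u\cdot e_t\ge c_t>0$, for small $\varepsilon$ and all $u\le\sigma$ in a neighbourhood of $t$. The neighbourhood and $c_t$ depend only on $Z^*$.

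By compactness, the quotient in (2.4) is bounded below when $u-u'$ is less than some number depending on $Z^*$. For larger $u-u'$ it converges uniformly to $|X^*_u-X^*_{u'}|/(u-u')$, which is bounded below by Lemma 6.2. This proves (6.1).

On $\{\sigma<T\}$ we have $\Gamma_\sigma\le2\eta$. Hence
$$\limsup_{\varepsilon\to0}\mathbb P(\sigma<T)\le\mathbb P(\Gamma^*\le2\eta),$$
and the right side tends to zero with $\eta$. On $\{\sigma=T\}$, the difference $X-\hat X$ tends to zero uniformly, and so does $V-\hat V$ if $s=1$. For $s>1$ and fixed $t$, the grid interval containing $t$ has an encounter with probability $O(\rho r_1^2\delta)\to0$, so $V_t-\hat V_t\to0$ in probability on this event. This proves (i).

### 6.3 Convergence in probability.

Let $Z'$ be a second particle in the same configuration, with an independent initial datum of density $f_0$ and its own auxiliary variables. Define $\sigma'$ and $\hat Z'$ as above. For the first particle, add $\operatorname{dist}(X[0,t],X'[0,T])$ to the list (2.4), and put $\sigma=0$ if $\sigma'<T$. Allow the factor $G$ of a weight to depend on both paths.

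Condition on $Z_0'$. Then $\bar w$ is a Lipschitz function of the two paths, and it vanishes unless both are regular and they are at distance at least $\eta$ from each other.

Proposition 3.1 holds for such functions. We introduce blocks along both trajectories, and $\Theta$ becomes the sum of two integrals. In Step 3, the integral along the other trajectory is included in $\Theta_2$ and satisfies the same bound.

In every application of Proposition 3.2, $y_0$ is within $o(1)$ of $X_t$. It is therefore at distance at least $\eta/2\ge\varepsilon^{-\kappa}L$ from $X'$, and that proof is unchanged. The other estimates concern only the first particle.

Thus Lemma 6.1 holds with $\hat Z'|_{[0,T]}$ included in the initial $\sigma$-field. Since $Z_0$ is independent of $\hat Z'$, the pair $(\hat Z,\hat Z')$ converges to two independent copies of $Z^*$. Their paths are almost surely disjoint, because $X^*_0$ has a density given $V_0^*$ and the difference set of two Lipschitz curves is null. The stopping times are now removed as in Section 6.2.

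So $\mathbb E[\Psi(Z)\Psi(Z')]\to(\mathbb E\Psi(Z^*))^2$. This means that the variance of $\mathbb E[\Psi(Z)\mid\omega]$ tends to zero, and (ii) follows. ∎

## 7. Proof of Proposition 2.2.

Put $\mathsf H=3/2-s\in(1/2,1)$ and $r=\rho^{-1/3}$. Write the potential of $F$, up to a constant, as $U_1+U_2$. Here $U_1$ is the centred sum of the potentials $q\Phi\chi(\cdot/r)$. Its variance is $O(r^{2\mathsf H})\to0$.

Rosenthal's inequality gives $\mathbb E|U_2(x)-U_2(x')|^p\le C_p|x-x'|^{p\mathsf H}$ for large $p$. The variances of these increments converge to $c|x-x'|^{2\mathsf H}$ with $c>0$, and the individual summands are $O(r^{\mathsf H})$. So $U_2(X_0+\cdot)-U_2(X_0)$ converges in law, locally uniformly, to a fractional Brownian field $\mathsf B$ of index $\mathsf H$, independent of $Z_0$.

Suppose that a limit as in the statement exists, and fix $t>0$. By Liouville's theorem and the tightness of $Z_t$, both $U_1(X_0)$ and $U_1(X_t)$ tend to zero in probability. The energy is conserved, and in the limit so is the speed. Hence $\mathsf B(X_t-X_0)=0$ in any joint limit. By self-similarity, the limit process satisfies
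$$\mathbb P\big(|X_t-X_0-tV_0|\le\alpha t\big)\le\mathbb P\big(\mathsf B\text{ has a zero in }\bar B(V_0,\alpha)\big).$$
The right side does not depend on $t$. It tends to zero with $\alpha$, because $\mathsf B$ is continuous and $\mathsf B(V_0)\ne0$ almost surely. For fixed $\alpha$, the left side tends to one as $t\to0$. This is a contradiction. ∎

## 8. Concluding remarks.

For exact power laws in three dimensions, the classification proposed in [NSV] holds for the true dynamics. The limit is of Boltzmann type for repulsive potentials with $s>1$, and of Landau type for $s=1$. For $1/2<s<1$ it is of neither type on the natural time scale.

Some questions are not settled here. We do not identify the limit for $s<1$, and we give no rate of convergence. We do not treat attractive potentials with $s>1$, nor the full class of $C^2$ potentials with power law tails considered in [NSV]. The multipole expansion of Section 3.2 needs many derivatives, and for $s=1$ we used that the potential is exactly harmonic.
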